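\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmintro}{Theorem}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\coev}{coev}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Jac}{Jac}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}

\title[Tilting modules and Kazama--Suzuki models]{Tilting modules, matrix factorizations and the Landau--Ginzburg/CFT correspondence for Kazama--Suzuki models}
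\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

This article proves the Landau--Ginzburg/conformal field theory correspondence for the defects of the Kazama--Suzuki models $SU(n+1)_k/U(n)$, for all $n,k\geq 1$. These $N=2$ superconformal theories were introduced in \cite{KS}. According to Lerche, Vafa and Warner \cite{LVW} and to Gepner \cite{Ge}, they are governed by the potential
\[
W=x_1^d+\cdots+x_n^d,\qquad d=n+k+1,
\]
written as a polynomial in the elementary symmetric functions. Each side has a monoidal category of defects. For the Landau--Ginzburg model, it is the category $\cM$ of graded matrix factorizations of $W\otimes 1-1\otimes W$ \cite{BR}. For the conformal theory, the rational supersymmetric defects form a fusion category $\cC_{n,k}$, the Neveu--Schwarz part of the coset. The correspondence predicts that $\cC_{n,k}$ is a full monoidal subcategory of $\cM$, and that the morphisms of all degrees between its objects are the chiral primary fields between defects.

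For $n=1$, the potential is $x^d$. Brunner and Roggenkamp \cite{BR} matched the fusion rules, and Carqueville and Runkel \cite{CR} compared some associativity constraints. The monoidal equivalence was proved by Davydov, Ros Camacho and Runkel \cite{DRR} for odd $d$, and by Ros Camacho and Wasserman \cite{RW} for all $d$. For $n=2$, Behr and Fredenhagen \cite{BF1,BF2} identified some of the rational defects and studied their fusion. As far as we know, the general case was open.

We use the construction by which Lacabanne \cite{La1,La2} categorified Fourier matrices of complex reflection groups. He enlarges a quantum group by a central torus, semisimplifies its tilting modules, passes to an integral subcategory, and trivializes invertible objects of the symmetric center. When a transparent fermion survives, he makes it oddly isomorphic to the unit. Applied to $\mathfrak{gl}_{n+1}\times\mathfrak{gl}_n$, this construction produces $\cC_{n,k}$, and we show that each of its steps takes place among matrix factorizations. Tilting modules give bimodules over the ring of symmetric polynomials, the negligible ones become contractible, and the transparent fermion becomes the parity shift.

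The chiral primary fields of the model lie in simple objects $O_\alpha$ of $\cC_{n,k}$, indexed by the partitions $\alpha\subseteq(k^n)$. We write $\Hom^s$ for even morphisms of degree $s$, where $\deg x_i=1$.

\begin{thmintro}\label{thm:main}
Let $n,k\geq 1$. There is a monoidal functor $F\colon\cC_{n,k}\to\cM$, sending the transparent fermion to the parity shift of the unit, with natural isomorphisms
\[
\Hom^s(F(X),F(Y))\simeq\bigoplus_{\substack{\alpha,\beta\subseteq(k^n)\\ |\alpha|+|\beta|=2s}}\Hom_{\cC_{n,k}}(O_\alpha\otimes O_\beta^*\otimes X,Y)
\]
for all $s$. In particular, $F$ is a monoidal equivalence onto a full subcategory of $\cM$.
\end{thmintro}

The right-hand side is the multiplicity of chiral defect fields in the conformal theory \cite{FFRS}. As in \cite{DRR}, the conformal side is defined by the categorical coset construction, and no vertex algebra enters the proofs. We do not treat boundary conditions.

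The image of $F$ is generated by two explicit bimodules $A$ and $B$. The bimodule $A$ and its Hecke symmetry are known from the quantum Satake correspondence \cite{El,CK,ET}, and for $n=2$ it is essentially the defect used in \cite{BF1}. The two maps $A\rightleftarrows B$ which drive our computation of morphisms are reminiscent of the mirabolic Satake equivalence \cite{BFGT}. None of these results is needed below.

Section \ref{sec:tilt} constructs $\cC_{n,k}$ from tilting modules and compares it with the coset. Section \ref{sec:bim} studies the two bimodules, and Section \ref{sec:mf} turns them into matrix factorizations. Theorem \ref{thm:main} is proved in Section \ref{sec:mor}. Two examples close the paper.

\section{Tilting modules and the Neveu--Schwarz category}\label{sec:tilt}

\subsection{Notations}

All categories are $\mathbb{C}$-linear. We fix $n,k\geq1$ and set $d=n+k+1$, $\xi=\exp(i\pi/d)$ and $\zeta=\xi^2$. Let $H_r$ be the Hecke algebra of $\mathfrak{S}_r$, with $(T_a-\xi)(T_a+\xi^{-1})=0$. Its symmetrizer is $\sum_w\xi^{l(w)}T_w$ and its antisymmetrizer is $\sum_w(-\xi)^{-l(w)}T_w$. For $r<d$, they are non-zero multiples of idempotents, which project onto the joint eigenspaces of the $T_a$ for $\xi$ and $-\xi^{-1}$. We denote their images in a tensor power $M^{\otimes r}$ by $S^rM$ and $\Lambda^rM$.

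\subsection{Tilting modules for $\mathfrak{gl}_N$}

Let $1\leq N<d$. Denote by $\cT_N$ the braided category of tilting modules for Lusztig's quantum group of $\mathfrak{gl}_N$ at $\xi$. Let $V_N$ be the vector representation and $T(\mu)$ the indecomposable object with highest weight $\mu\in\Z^N$. Its degree is $|\mu|=\sum_i\mu_i$. We use the following standard facts. See \cite{DPS,Ha} for the first one, and \cite{AP,Sa,Br} for the others.

\begin{enumerate}
\item[(T1)] The braiding defines a surjection $H_r\to\End(V_N^{\otimes r})$. Its kernel is zero if $r\leq N$, and is otherwise generated by the antisymmetrizer of $H_{N+1}$. Since $N<d$, every $T(\mu)$ with $\mu_N\geq0$ is a summand of $V_N^{\otimes|\mu|}$. The object $\det_N=\Lambda^NV_N$ is invertible.
\item[(T2)] The module $T(\mu)$ is negligible if and only if $\mu_1-\mu_N>d-N$. Otherwise it is simple, and we denote it by $L(\mu)$. The quotient of $\cT_N$ by the morphisms factoring through negligible modules is a semisimple rigid braided category $\cV_N$.
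\item[(T3)] For $L(\mu)$ in $\cV_N$, put $a_i=\mu_i-i+1$. These integers have distinct residues modulo $d$, which form a set $\Sigma(\mu)\subset\Z/d\Z$. In $\cV_N$, the object $V_N\otimes L(\mu)$ is the sum of the $L(\mu+\varepsilon_i)$ with $a_i+1\notin\Sigma(\mu)$. The double braiding acts on $L(\mu+\varepsilon_i)$ by $\zeta^{a_i}$.
\item[(T4)] The object $J_N=\det_N\otimes S^{d-N}V_N$, of degree $d$, is invertible in $\cV_N$. Tensoring by it replaces $(a_1,\ldots,a_N)$ by $(a_N+d,a_1,\ldots,a_{N-1})$.
\end{enumerate}

Thus two simple objects have the same set $\Sigma$ exactly when they differ by a power of $J_N$. By (T3), $J_N$ has trivial double braiding with $V_N$, so it is transparent.

\begin{lemma}\label{lem:negl}
If $N\geq2$, every indecomposable negligible module is a summand of $S^{d-N+1}V_N\otimes T$ for some $T$ in $\cT_N$.
\end{lemma}

\begin{proof}
The dominant weights with $\mu_1-\mu_N=d-N+1$ lie in a single facet, the upper wall of the fundamental alcove. One of them is the highest weight of $S^{d-N+1}V_N$, so the translation principle gives the claim for all of them. Any other negligible highest weight is $\mu+\nu$, with $\mu$ on this wall and $\nu$ dominant, and $T(\mu+\nu)$ is a summand of $T(\mu)\otimes T(\nu)$.
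\end{proof}

\subsection{An integral subcategory and its partial modularization}

Consider the braided category
\[
\cE=\cV_{n+1}\boxtimes\cV_n^{\mathrm{rev}},
\]
where the second factor has the reverse braiding. We denote the braiding of $\cE$ by $c$, and put
\[
V=V_{n+1}\boxtimes\one,\quad U=\one\boxtimes V_n,\quad \gamma={\det}_{n+1}\boxtimes{\det}_n^{-1},\quad I=J_{n+1}\boxtimes J_n^{-1}.
\]
The \emph{charge} of $L(\mu)\boxtimes L(\lambda)$ is $|\mu|+|\lambda|$. The objects $V$, $U$ and $\gamma$ have charge $1$. Let $\cD$ be the subcategory of charge $0$. It contains the transparent object $I$.

\begin{lemma}\label{lem:scalar}
Let $X$ be simple in $\cD$. If its double braidings with $V$ and with $U$ are the same scalar, then $X$ is a power of $I$.
\end{lemma}

\begin{proof}
Write $X=L(\mu)\boxtimes L(\lambda)$. By (T3), $\Sigma(\mu)$ and $\Sigma(\lambda)$ are cyclic intervals. If $a$ and $b$ are their upper ends, the two scalars are $\zeta^a$ and $\zeta^{-b}$, so $a+b\equiv0\bmod d$. The two sets are those of $\det_{n+1}^a$ and $\det_n^b$, so the charge is congruent to $(n+1)a+nb$. Hence $a\equiv b\equiv0$, and $X=J_{n+1}^{j}\boxtimes J_n^{j'}$. The charge being zero, $j+j'=0$.
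\end{proof}

The self-braiding of $I$ is $\pm1$, so that of $I^2$ is trivial. Following \cite{Mu} and \cite[Section 3]{La1}, we define $\cC=\cC_{n,k}$ to have the objects of $\cD$ and the morphisms
\[
\Hom_{\cC}(X,Y)=\bigoplus_{j\in\Z}\Hom_{\cD}(X,I^{2j}\otimes Y).
\]
Composition multiplies the powers of $I^2$. The tensor product of morphisms first moves these powers to the left with $c$.

For $\alpha\subseteq(k^n)$, we put $V_\alpha=L(\alpha)\boxtimes\one$, $U_\alpha=\one\boxtimes L(\alpha)$ and $O_\alpha=V_\alpha\otimes U_\alpha^*$.

\begin{proposition}\label{prop:C}
The category $\cC$ is a braided fusion category with $\frac2d\binom dn\binom d{n+1}$ simple objects. Its transparent simple objects are $\one$ and $I$. The objects $O_\alpha$ and $I\otimes O_\alpha$, for $\alpha\subseteq(k^n)$, are simple and pairwise non-isomorphic.
\end{proposition}

\begin{proof}
Tensoring by $I^2$ raises $|\mu|$ by $2d$. It therefore acts freely on the simple objects of $\cD$, and the orbits are the simple objects of $\cC$. The orbits of $I$ correspond to the pairs $(\Sigma(\mu),\Sigma(\lambda))$ of charge zero modulo $d$. Tensoring by $\gamma$ shows that they make up a fraction $1/d$ of all pairs, which gives the count.

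A simple object centralizing $V\otimes U^*$ satisfies the hypothesis of Lemma \ref{lem:scalar}. This gives the second claim. Finally, the integers $a_i$ attached to $V_\alpha$ lie in $[-n,k]$, which has $d$ elements. Their residues thus determine $\alpha$.
\end{proof}

\subsection{Comparison with the coset}

Let $\cC(\mathfrak{sl}_N,d-N)$ be the Verlinde category of level $d-N$, realized by tilting modules at $\xi$. Put $m=n(n+1)d$, and let $\mathcal{U}$ be the pointed braided category of $\Z/m\Z$ with quadratic form $\exp(i\pi a^2/m)$. The Neveu--Schwarz part of $\mathfrak{so}_{2n}$ at level one is $\mathrm{sVec}$, with odd line $\psi$. Consider
\[
\mathcal{K}=\cC(\mathfrak{sl}_{n+1},k)\boxtimes\cC(\mathfrak{sl}_n,k+1)^{\mathrm{rev}}\boxtimes\mathcal{U}^{\mathrm{rev}}\boxtimes\mathrm{sVec}.
\]
The identification current $G=(k\varpi_1,((k+1)\varpi_1)^*,d,\psi)$ has order $n(n+1)$ and acts freely. Its twist is trivial, because
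\[
\frac{kn}{2(n+1)}-\frac{(k+1)(n-1)}{2n}-\frac{d}{2n(n+1)}+\frac12=0.
\]
An object $(\mu,\lambda,a,\epsilon)$ centralizes $G$ if and only if
\[
a\equiv|\mu|\bmod n+1\qquad\text{and}\qquad a\equiv-|\lambda|\bmod n.
\]
The Neveu--Schwarz category of the coset is, by definition, the de-equivariantization of this centralizer by $\langle G\rangle$. These are the selection rules and field identifications of \cite{LVW}, with $\lambda$ replaced by its dual.

\begin{proposition}
The Neveu--Schwarz category of the coset is braided equivalent to $\cC_{n,k}$.
\end{proposition}

\begin{proof}
On modules of degrees $a$ and $b$, the braiding of $\mathfrak{gl}_N$ is $\xi^{ab/N}$ times that of $\mathfrak{sl}_N$. Since $\xi^{ab/(n+1)-ab/n}=\exp(-i\pi ab/m)$, restriction defines a braided functor $\cD\to\mathcal{K}$, sending $L(\mu)\boxtimes L(\lambda)$ to $(\mu,\lambda,|\mu|,\one)$. It reaches every simple object of the centralizer with $\epsilon=\one$, hence every orbit of $G$. It sends $I$ to $G\otimes\psi$, and it identifies two simple objects exactly when they differ by a power of $I^{n(n+1)}$. As $n(n+1)$ is even, the induced braided functor from $\cC$ to the de-equivariantization is bijective on classes of simple objects.
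\end{proof}

\section{Two bimodules over symmetric polynomials}\label{sec:bim}

\begin{center}
\fbox{\parbox{0.85\textwidth}{\textbf{Notations.} \emph{We set $R=\mathbb{C}[x_1,\ldots,x_n]^{\mathfrak{S}_n}$ and $P(t)=\prod_i(t-x_i)$. The power sums are $p_j$, so that $W=p_d$. We denote by $\cB$ the monoidal category of $\frac12\Z$-graded $R$-bimodules which are free of finite rank on the left, and on which the two actions of $W$ agree.}}}
\end{center}

\subsection{Definition}

Let $Q$ be $P$ or $tP$, of degree $N=n$ or $n+1$, and let $M=R[z]/(Q(z))$. In $M[t]$, write $Q(t)=(t-z)Q_0(t)$ and put $Q'(t)=(t-\zeta z)Q_0(t)$. As $Q'(0)=\zeta Q(0)$, there is an algebra morphism $R\to M$, $f\mapsto f'$, sending the coefficients of $Q$ to those of $Q'$. We let $R$ act on the right through this morphism, and place $1\in M$ in degree $-(N-1)/2$. This defines two bimodules
\[
A=R[z]/(P(z))\qquad\text{and}\qquad B=R[z]/(zP(z)).
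\]
The tensor power $M^{\otimes r}$ is a quotient of $R[z_1,\ldots,z_r]$, free of rank $N^r$ over $R$. Taking logarithms in $(t-z)Q'=(t-\zeta z)Q$ shows that its right action is given by
\begin{equation}\label{eq:right}
p_j'=p_j+(\zeta^j-1)(z_1^j+\cdots+z_r^j)\qquad(j\geq1).
\end{equation}
In particular $W'=W$, so $A$ and $B$ belong to $\cB$. There are exact sequences of bimodules
\begin{equation}\label{eq:ses}
0\to A\xrightarrow{\iota}B\xrightarrow{v}R\to0,\qquad 0\to R\xrightarrow{u}B\xrightarrow{\rho}A\to0.
\end{equation}
Here $\iota$ and $u$ are the multiplications by $z$ and $P(z)$, while $v$ and $\rho$ are the quotient maps. The maps $\iota$ and $\rho$ have degree $1/2$, and $u$ and $v$ have degree $n/2$. Both $\iota\rho$ and $\rho\iota$ are the multiplication by $z$. The sequences split on the left, so they remain exact after tensoring on either side with an object of $\cB$.

\subsection{Action of the Hecke algebra}

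Let $s_a$ exchange $z_a$ and $z_{a+1}$, and put
\[
\partial_a=\frac{1-s_a}{z_{a+1}-z_a},\qquad \ell_a=\xi z_a-\xi^{-1}z_{a+1},\qquad T_a=\xi+\ell_a\partial_a.
\]
These Demazure--Lusztig operators define an action of $H_r$ on $R[z_1,\ldots,z_r]$, linear over symmetric polynomials. For $r=2$ we drop the index $a$. Evaluation on $1$ and $z_2$ gives
\begin{equation}\label{eq:affine}
Tz_1T=z_2.
\end{equation}

\begin{lemma}
This action descends to an action of $H_r$ on the bimodule $M^{\otimes r}$, which commutes with $\iota^{\otimes r}$ and $\rho^{\otimes r}$.
\end{lemma}

\begin{proof}
It suffices to treat $r=2$. The ideal defining $M^{\otimes2}$ is generated by $Q(z_1)$ and $\ell D$, where $D=\partial(Q(z_2))$ is symmetric. It is stable, because
\[
\ell\partial(fQ(z_1))=\ell\partial(f)Q(z_1)-s(f)\ell D,\qquad \ell\partial(f\ell D)=\partial(f\ell)\,\ell D.
\]
The right action \eqref{eq:right} is by symmetric polynomials, so it commutes with $T$. The maps $\iota^{\otimes 2}$ and $\rho^{\otimes 2}$ are induced by the multiplications by $z_1z_2$ and by $1$.
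\end{proof}

\subsection{Symmetric and exterior powers}

For $r<d$, the bimodule $S^rM$ is the image of $R[z_1,\ldots,z_r]^{\mathfrak{S}_r}$ in $M^{\otimes r}$. Denote by $R_\zeta$ the invertible bimodule $R$ with right action $p_j'=\zeta^jp_j$.

\begin{lemma}\label{lem:det}
The antisymmetrizer of $H_{N+1}$ vanishes on $M^{\otimes(N+1)}$. For $r<d$, the rank of $S^rM$ is $\binom{N+r-1}{r}$. There is an isomorphism $\Lambda^NM\simeq R_\zeta$ of degree zero.
\end{lemma}

\begin{proof}
The free module $M^{\otimes r}$ and its Hecke action are defined over $\mathbb{C}[q^{\pm1}]$, with $q$ in place of $\xi$. At $q=1$ we get the permutation action on a tensor power of a free module of rank $N$. The rank of an idempotent is constant on the connected open set where it is defined. This gives the first two claims, and shows that $\Lambda^NM$ has rank one.

A polynomial $f$ satisfies $T_af=-\xi^{-1}f$ if and only if $f/\ell_a$ is an $s_a$-invariant polynomial. This holds for all $a$ when $f$ is
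\[
\Delta=\prod_{1\leq a<b\leq N}(\xi z_a-\xi^{-1}z_b).
\]
For any other such $f$, the fraction $f/\Delta$ is symmetric. As $\zeta^2\neq1$, no $\mathfrak{S}_N$-orbit of linear forms consists of factors of $\Delta$, so $f/\Delta$ is a polynomial. Therefore $\Lambda^NM$ is generated by $\Delta$, which has degree zero in $M^{\otimes N}$.

To find the right action, take $x$ generic and evaluate at the point $z=(x_1,\ldots,x_n)$ for $A$, or $z=(x_1,\ldots,x_n,0)$ for $B$. There $\Delta\neq0$, and \eqref{eq:right} gives $p_j'=\zeta^jp_j$.
\end{proof}

\begin{lemma}\label{lem:sym}
For $1\leq r<d$, there are exact sequences
\begin{gather}
0\to S^rA\xrightarrow{\iota^{\otimes r}}S^rB\xrightarrow{\id\otimes v}S^{r-1}B\to0,\label{eq:sym1}\\
0\to B\xrightarrow{e(\id\otimes u)}S^2B\xrightarrow{\rho\otimes\rho}S^2A\to0,\label{eq:sym2}
\end{gather}
where $e\in H_2$ is the symmetrizing idempotent.
\end{lemma}

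\begin{proof}
In \eqref{eq:sym1}, the first map is a split injection of left modules, and it is the multiplication by $z_1\cdots z_r$. The second map sets $z_r=0$, so it is surjective and the composite vanishes. The ranks add up.

In \eqref{eq:sym2}, the second map is surjective, with kernel $e(\ker z_1+\ker z_2)$. By \eqref{eq:affine} we have $T(\ker z_2)=\ker z_1$. Hence this kernel is $e(\ker z_2)$, the image of the first map. It has rank $n+1$, so the first map is injective.
\end{proof}

In $R\otimes R$, we write $f=f\otimes1$ and $f'=1\otimes f$. Put $S=(R\otimes R)/(W-W')$.

\begin{proposition}\label{prop:perfect}
The bimodule $S^{k+1}B$ has a finite free resolution over $S$.
\end{proposition}

\begin{proof}
For $j<d$, put $\pi_j=(p_j'-p_j)/(\zeta^j-1)$. Let $f_j$ be the polynomial in $\pi_1,\ldots,\pi_j$ which expresses the $j$-th elementary symmetric function in terms of power sums. By \eqref{eq:right}, $f_j$ acts on $S^{k+1}B$ as the $j$-th elementary symmetric function of $z_1,\ldots,z_{k+1}$. We obtain a surjection
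\[
S/(f_{k+2},\ldots,f_{d-1})\longrightarrow S^{k+1}B.
\]

Consider a common zero of the $n$ polynomials $f_{k+2},\ldots,f_{d-1},W-W'$, with left variables $0$ and right variables $y_1,\ldots,y_n$. Choose numbers $z_1,\ldots,z_{k+1}$ whose elementary symmetric functions are the values of $f_1,\ldots,f_{k+1}$. Then
\[
p_j(y)+p_j(z)=p_j(\zeta z)\qquad(1\leq j\leq d).
\]
The multisets $y\cup z$ and $\{0^n\}\cup\zeta z$ have $d$ elements, so they are equal. Counting their non-zero elements gives $y=0$.

These $n$ polynomials thus form a regular sequence. The source of the surjection is free over $R$, of rank $(k+2)\cdots d/n!=\binom dn$. This is also the rank of $S^{k+1}B$. Hence $S^{k+1}B$ is the quotient of $S$ by a regular sequence.
\end{proof}

\subsection{A functor on tilting modules}

Let $\cT=\cT_{n+1}\boxtimes\cT_n^{\mathrm{rev}}$. We use the notation $V$, $U$ and $c$ in $\cT$ as in $\cE$.

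\begin{proposition}\label{prop:Phi}
There is a monoidal functor $\Phi\colon\cT\to\cB$, with values in morphisms of degree zero, such that $\Phi(V)=B$ and $\Phi(U)=A$ compatibly with the Hecke actions. Omitting $\Phi$, we have for every object $X$
\begin{equation}\label{eq:nat}
c_{V,X}(\iota\otimes\id)=(\id\otimes\iota)c_{U,X},\qquad c_{X,U}(\id\otimes\rho)=(\rho\otimes\id)c_{X,V}.
\end{equation}
\end{proposition}

\begin{proof}
Use $\iota$ to embed every tensor word in $A$ and $B$ into a power of $B$. Then $A\otimes B$ and $B\otimes A$ are the images of $z_1$ and $z_2$. By \eqref{eq:affine}, $T$ restricts to an isomorphism $\sigma\colon A\otimes B\to B\otimes A$. It also restricts to the Hecke operator of $A\otimes A$.

Send $V^{\otimes a}\otimes U^{\otimes b}$ to $B^{\otimes a}\otimes A^{\otimes b}$, and define the monoidal structure by moving the factors $A$ to the right with $\sigma$. This structure is associative, and the braid relation makes it natural for both Hecke actions. By (T1) and Lemma \ref{lem:det}, we get $\Phi$ on the category $\cT^+$ of polynomial tilting modules. Moreover $\Phi(\delta)$ is invertible, where $\delta=\det_{n+1}\boxtimes\det_n$.

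To extend $\Phi$, let $\mathcal{N}$ be the category of left $\cT^+$-module functors $\cT\to\cB$. The module $\cT$ is the increasing union of the free modules $\cT^+\otimes\delta^{-r}$. So $\mathcal{N}$ is the limit of a sequence of copies of $\cB$, whose transition functors are the equivalences $\Phi(\delta)\otimes-$. Hence evaluation at $\one$ is an equivalence of right $\cB$-modules $\mathcal{N}\simeq\cB$. Precomposition with right multiplications is an action of $\cT$ on $\mathcal{N}$ by $\cB$-module functors. This action is a monoidal functor $\cT\to\cB$ extending $\Phi$.

The images of $c_{V,V}$, $c_{U,V}$, $c_{V,U}$ and $c_{U,U}$ are the restrictions of $T$, $T$, $T^{-1}$ and $T^{-1}$. Under our embeddings, $\iota$ becomes an inclusion and $\rho$ the multiplication by $z$. For $X=U$ or $V$, the first identity in \eqref{eq:nat} is then immediate, and the second is $T^{-1}z_2=z_1T$. Both pass to tensor products, summands and inverses of objects.
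\end{proof}

\section{Matrix factorizations}\label{sec:mf}

\subsection{The monoidal category $\cM$}

A factorization is a free $\Z/2\Z\times\frac12\Z$-graded $R\otimes R$-module, with an odd differential of degree $d/2$ whose square is $W-W'$. We consider those which are homotopy equivalent to factorizations of finite rank. The space $\Hom^s$ consists of homotopy classes of even morphisms of degree $s$, and it vanishes for $s\ll0$. The category $\cM$ has morphism spaces $\Hom^0$. The parity shift $\Pi$ does not change degrees.

The product $\otimes_R$ makes $\cM$ a monoidal category, whose unit $\one$ is the Koszul factorization of the diagonal \cite{CR,CM}. Its differential is the sum of the Koszul differential and of a term raising the Koszul degree. The unit constraints are induced by the augmentation $\one\to R$.

The partial derivatives of $W$ with respect to the elementary symmetric functions are non-zero multiples of the complete symmetric functions $h_{k+1},\ldots,h_{k+n}$. Thus the Jacobian ring $\Jac(W)$ is the cohomology ring of the Grassmannian $\mathrm{Gr}(n,n+k)$, and its top degree is $nk$. The singularity being isolated, we have \cite{Dy}
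\begin{equation}\label{eq:jac}
\bigoplus_s\Hom^s(\one,\one)=\Jac(W),\qquad\bigoplus_s\Hom^s(\Pi\one,\one)=0.
\end{equation}

\subsection{From bimodules to factorizations}

For $M$ in $\cB$, put $\St(M)=M\otimes_R\one$. This is a factorization of finite rank. It is the way factorizations are attached to fusion functors in \cite{BF2}.

\begin{lemma}\label{lem:St}
The functor $\St$ is monoidal. A short exact sequence in $\cB$, with maps of degrees $a$ and $b$, gives functorially an exact triangle with connecting map of degree $d/2-a-b$. If $M$ has a finite free resolution over $S$, then $\St(M)\simeq0$.
\end{lemma}

\begin{proof}
The monoidal structure $M\otimes\one\otimes M'\otimes\one\to M\otimes M'\otimes\one$ is given by the augmentation of the first unit. It is associative, and it is a homotopy equivalence since the left unit constraint is one. A short exact sequence gives a sequence of factorizations which splits over $R\otimes R$, whence the triangle.

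For the last claim, view $M$ as a factorization with zero differential, and let $K$ be the kernel of $\St(M)\to M$. It is bounded and exact for the Koszul differential. Let $X$ be a factorization of finite rank. The complex $\Hom_{R\otimes R}(X,K)$ is exact, since one can repeatedly remove the component of lowest Koszul degree of a cycle by subtracting a boundary. The complex $\Hom_{R\otimes R}(X,S)$ is exact too. By induction on the length of a resolution, so is $\Hom_{R\otimes R}(X,M)$. Hence every morphism $X\to\St(M)$ is null-homotopic, and we take $X=\St(M)$.
\end{proof}

\begin{proposition}\label{prop:F}
The functor $\St\circ\Phi$ factors through a monoidal functor $F\colon\cE\to\cM$. There are isomorphisms $F(\gamma)\simeq\one$ and $F(I)\simeq\Pi\one$ of degree zero.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:perfect}, $\St$ kills $S^{k+1}B$. If $n\geq2$, then $k+2<d$ and $\St$ also kills the summand $S^{k+2}B$ of $S^{k+1}B\otimes B$. It then kills $S^{k+2}A$, by \eqref{eq:sym1}. If $n=1$, the category $\cT_n$ has no non-zero negligible object. Lemma \ref{lem:negl} and (T2) now give $F$.

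Lemma \ref{lem:det} gives $F(\gamma)\simeq\one$. For $r=k+1$, the middle term of \eqref{eq:sym1} is killed, and the connecting map has degree
\[
\frac d2-\frac{k+1}2-\frac n2=0.
\]
Hence $F(S^kV)\simeq\Pi F(S^{k+1}U)$, and so $F(I)\simeq\Pi\one$.
\end{proof}

\section{Computation of the morphisms}\label{sec:mor}

\begin{center}
\fbox{\parbox{0.85\textwidth}{\textbf{Notations.} \emph{Let $\cP$ be the graded rigid monoidal category with the objects of $\cE$ and the morphism spaces $\bigoplus_s\Hom^s(F(X),F(Y))$. We omit $F$ and $\St$ from the notation. Let $\cJ$ be the ideal of $\cP$ generated, under composition and tensor product, by $\iota\colon U\to V$ and $\rho\colon V\to U$. The sign $\equiv$ means congruence modulo $\cJ$.}}}
\end{center}

\subsection{The ideal $\cJ$}

The adjunction isomorphisms of $\cP$ preserve the degrees and $\cJ$. If $Y\neq0$, then $\one$ is a summand of $Y^*\otimes Y\simeq Y\otimes Y^*$. So $g\equiv0$ as soon as $\id_Y\otimes g\equiv0$ or $g\otimes\id_Y\equiv0$. Put
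\[
\eta=(\iota\otimes\id)\coev_U\colon\one\to V\otimes U^*,\qquad\bar\eta=(\rho\otimes\id)\coev_V\colon\one\to U\otimes V^*.
\]
These morphisms have degree $1/2$. By \eqref{eq:nat}, they satisfy
\begin{equation}\label{eq:nateta}
c_{V\otimes U^*,X}(\eta\otimes\id_X)=\id_X\otimes\eta,\qquad c_{X,U\otimes V^*}^{-1}(\bar\eta\otimes\id_X)=\id_X\otimes\bar\eta.
\end{equation}

\begin{lemma}\label{lem:J}
\leavevmode
\begin{enumerate}
\item Every morphism $X\to Y$ in $\cJ$ is of the form $h(\eta\otimes\id_X)+h'(\bar\eta\otimes\id_X)$, with $h$ and $h'$ in $\cP$.
\item The endomorphisms of $\one$ of positive degree lie in $\cJ$.
\item If $\iota g=0$, or if $g(\rho\otimes\id_X)=0$, then $g$ lies in $\cJ$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:nat}, the ideal is spanned by the morphisms $f(\iota\otimes\id_Z)g$ and $f(\rho\otimes\id_Z)g$. The first one equals
\[
f(\id_V\otimes\ev_U\otimes\id_Z)(\id_{V\otimes U^*}\otimes g)(\eta\otimes\id_X),
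\]
and the second one is rewritten in the same way.

(2) On $\Lambda^nA\simeq R_\zeta$, formula \eqref{eq:right} shows that $p_j$ acts as $z_1^j+\cdots+z_n^j$ for $1\leq j\leq n$. Since $z=\rho\iota$, we get $p_j\equiv0$. These elements generate $\Jac(W)$.

(3) Tensor the first sequence of \eqref{eq:ses} on the left by $B$. It receives a morphism from the sequence \eqref{eq:sym1} for $r=2$, which is the identity on the last terms and is $\iota\otimes\id\colon S^2A\to B\otimes A$ on the first terms. So its connecting map $\Pi\St(B)\to\St(B\otimes A)$ factors through $\iota\otimes\id$. If $\iota g=0$, then $\id_V\otimes g$ factors through this connecting map. Hence $g\equiv0$.

In the other case, we may assume $X=\one$ by adjunction. Tensor the second sequence of \eqref{eq:ses} on the left by $B$. It maps to \eqref{eq:sym2} by $(\id,e,e(\rho\otimes\id))$. So its connecting map $\St(B\otimes A)\to\Pi\St(B)$ factors through $\rho\otimes\id$. If $g\rho=0$, then $\id_V\otimes g$ factors through this map, and again $g\equiv0$.
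\end{proof}

The next proposition is the main step. Modulo $\cJ$, a morphism crosses $U$ and $V$ in the same way, because the cones of $\iota$ and $\rho$ are shifts of the unit.

\begin{proposition}\label{prop:key}
Let $\varphi\colon X\to\one$ be a homogeneous morphism of $\cP$. There are morphisms $\varphi^\pm\colon X\to\one$ of the same degree such that, for both $Y=U$ and $Y=V$,
\[
(\varphi\otimes\id_Y)c_{Y,X}\equiv\id_Y\otimes\varphi^+,\qquad(\varphi\otimes\id_Y)c_{X,Y}^{-1}\equiv\id_Y\otimes\varphi^-.
\]
\end{proposition}

\begin{proof}
Denote the left-hand sides by $\varphi_Y^+$ and $\varphi_Y^-$. We use the exact triangles given by \eqref{eq:ses}, and their tensor products with $X$.

By \eqref{eq:nat}, we have $\varphi_V^+(\iota\otimes\id)=\iota\varphi_U^+$. Hence $v\varphi_V^+(\iota\otimes\id)=0$, and there exists $\varphi^+$ with
\[
v\varphi_V^+=\varphi^+(v\otimes\id_X)=v(\id_V\otimes\varphi^+).
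\]
Therefore $\varphi_V^+-\id_V\otimes\varphi^+=\iota\chi$ for some $\chi$, which is the claim for $V$. Composing with $\iota\otimes\id$ gives
\[
\iota\bigl(\varphi_U^+-\id_U\otimes\varphi^+-\chi(\iota\otimes\id)\bigr)=0.
\]
The claim for $U$ follows from Lemma \ref{lem:J}(3).

Likewise $\rho\varphi_V^-=\varphi_U^-(\rho\otimes\id)$. Hence $\rho\varphi_V^-(u\otimes\id)=0$, and there exists $\varphi^-$ with
\[
\varphi_V^-(u\otimes\id_X)=u\varphi^-=(\id_V\otimes\varphi^-)(u\otimes\id_X).
\]
Therefore $\varphi_V^--\id_V\otimes\varphi^-=\chi'(\rho\otimes\id)$ for some $\chi'$. Composing with $\rho$ gives $(\varphi_U^--\id_U\otimes\varphi^--\rho\chi')(\rho\otimes\id)=0$, and Lemma \ref{lem:J}(3) applies again.
\end{proof}

\begin{corollary}\label{cor:key}
Let $X$ be simple in $\cD$. If some morphism $\varphi\colon X\to\one$ of $\cP$ is not in $\cJ$, then $X$ is a power of $I^2$.
\end{corollary}

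\begin{proof}
We may take $\varphi$ homogeneous. By Proposition \ref{prop:key}, we have $\varphi^-\not\equiv0$. For $Y=U$ or $V$, the double braiding $g_Y=c_{X,Y}c_{Y,X}$ satisfies $(\id_Y\otimes\varphi^-)g_Y\equiv\id_Y\otimes\varphi^+$. By adjunction,
\[
\varphi^-(\ev_Y\otimes\id_X)(\id_{Y^*}\otimes g_Y)\equiv\varphi^+(\ev_Y\otimes\id_X).
\]
Compose with a section of $\ev_Y$. As $X$ is simple in $\cE$, we obtain $\varphi^+\equiv\theta\varphi^-$ for a scalar $\theta$, which cannot depend on $Y$. Thus $\varphi^-h\equiv0$, where
\[
h=(\ev_Y\otimes\id_X)(\id_{Y^*}\otimes(g_Y-\theta)).
\]
The morphism $h$ belongs to $\cE$ and has a simple target, so it is zero or a split epimorphism. As $\varphi^-\not\equiv0$, it is zero. So $g_U$ and $g_V$ both equal $\theta$, and $X$ is a power of $I$ by Lemma \ref{lem:scalar}. The exponent is even by \eqref{eq:jac}.
\end{proof}

\subsection{Morphisms of degree zero}

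Fix an isomorphism $\omega\colon F(I^2)\to\one$ of degree zero.

\begin{theorem}\label{thm:zero}
The category $\cP$ has no non-zero morphism of negative degree, and $\cJ$ is the span of its morphisms of positive degree. The restriction of $F$ to $\cD$ extends to a fully faithful monoidal functor $\cC\to\cM$.
\end{theorem}

\begin{proof}
We have $\gamma\simeq\one$ in $\cP$. By rigidity, every morphism space of $\cP$ is therefore a sum of spaces $\Hom_{\cP}(X,\one)$ with $X$ simple in $\cD$. Since $I^2\simeq\one$ in $\cP$, there are only finitely many such graded spaces up to isomorphism. So there is a smallest degree $s_0$ of a non-zero morphism.

By Lemma \ref{lem:J}(1), the ideal $\cJ$ vanishes in degrees less than $s_0+1/2$. On the other hand, Corollary \ref{cor:key} and Lemma \ref{lem:J}(2) show that $\cP/\cJ$ is concentrated in degree zero. Hence $s_0=0$, and the first two claims follow. Moreover, for $X$ simple in $\cD$,
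\begin{equation}\label{eq:zero}
\Hom^0(F(X),\one)=\begin{cases}\mathbb{C}\,\omega^{\otimes j}&\text{if }X=I^{2j},\\0&\text{otherwise.}\end{cases}
\end{equation}

Apply Proposition \ref{prop:key} to $\omega$. Congruences of degree zero are equalities, and $\omega^+=\theta\omega$ for a non-zero scalar $\theta$. The identity
\[
(\omega\otimes\id_Y)c_{Y,I^2}=\theta^{r}\id_Y\otimes\omega
\]
therefore holds with $r=1$ for $Y=U$ and $Y=V$. By the hexagon axiom, it holds for every $Y$ of charge $r$. In particular, it holds with $r=0$ on $\cD$.

We now send $f\colon X\to I^{2j}\otimes Y$ to $(\omega^{\otimes j}\otimes\id)F(f)$. This respects composition, and the identity above shows that it respects tensor products. The resulting functor is fully faithful by \eqref{eq:zero} and rigidity.
\end{proof}

\subsection{Chiral fields}

From now on we restrict $\cP$ to the objects of $\cD$, so that its part of degree zero is $\cC$.

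Let $e$ be a primitive idempotent of $H_r$. By (T1), $eV_{n+1}^{\otimes r}$ is either zero or a module $T(\alpha)$, and in the second case $\alpha$ determines $e$ up to conjugacy. The module $eV_n^{\otimes r}$ is the sum of the weight spaces of $eV_{n+1}^{\otimes r}$ with last coordinate zero. So it vanishes if $\alpha_{n+1}>0$, and it is the indecomposable module $T(\alpha)$ otherwise. Both modules survive in $\cE$ exactly when $\alpha\subseteq(k^n)$.

As $\iota^{\otimes r}$ commutes with $H_r$, it is a direct sum of zero maps and of copies of morphisms $\iota_\alpha\colon U_\alpha\to V_\alpha$, where $\alpha\subseteq(k^n)$ and $|\alpha|=r$. Similarly, $\rho^{\otimes r}$ gives morphisms $\rho_\alpha\colon V_\alpha\to U_\alpha$. Adjunction turns them into morphisms of degree $|\alpha|/2$,
\[
\eta_\alpha\colon\one\to O_\alpha\qquad\text{and}\qquad\bar\eta_\alpha\colon\one\to O_\alpha^*.
\]
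By \eqref{eq:nateta}, $\eta^{\otimes r}$ corresponds to $\iota^{\otimes r}$ under adjunction, up to braidings. So $\eta^{\otimes r}$ is a sum of morphisms $h\eta_\alpha$, and each $\eta_\alpha$ is of the form $h'\eta^{\otimes r}$, with $h$ and $h'$ in $\cD$. The same holds for $\bar\eta$. In particular, $\eta_\alpha$ and $\bar\eta_\alpha$ also satisfy \eqref{eq:nateta}. Put
\[
Z=\bigoplus_{\alpha,\beta\subseteq(k^n)}O_\alpha\otimes O_\beta^*,\qquad\eta_Z=\sum_{\alpha,\beta}\eta_\alpha\otimes\bar\eta_\beta\colon\one\to Z.
\]

\begin{theorem}\label{thm:all}
For every $X$ in $\cC$, the map $\Hom_{\cC}(Z,X)\to\Hom_{\cP}(\one,X)$, $g\mapsto g\eta_Z$, is bijective.
\end{theorem}

\begin{proof}
We argue by induction on the degree, using Theorem \ref{thm:zero} and Lemma \ref{lem:J}(1). Every morphism $\one\to X$ is a sum of tensor words in $\eta$ and $\bar\eta$, each followed by a morphism of $\cC$. By \eqref{eq:nateta}, the words can be reordered as $\eta^{\otimes a}\otimes\bar\eta^{\otimes b}$. This proves surjectivity.

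We next show that no component of $\eta_Z$ vanishes. Let $\tau=(k^n)$. The only component of degree $nk$ is $\eta_\tau\otimes\bar\eta_\tau$. It is non-zero by surjectivity, since $\Jac(W)$ is non-zero in that degree. By (T3), $V_\tau$ is a summand of $V_\alpha\otimes V^{\otimes(nk-|\alpha|)}$. Decomposing the corresponding idempotent in $H_{nk}$, we see that $\iota_\tau$ is a summand of $\iota_\alpha\otimes\iota^{\otimes(nk-|\alpha|)}$. Hence $\eta_\tau$ factors through $\eta_\alpha$ in $\cP$. Likewise $\bar\eta_\tau$ factors through $\bar\eta_\beta$. So $\eta_\alpha\otimes\bar\eta_\beta\neq0$.

Give $Z$ the half-braiding $b_Y\colon Z\otimes Y\to Y\otimes Z$ which uses $c$ on $O_\alpha$ and the reverse braiding on $O_\beta^*$. By \eqref{eq:nateta},
\begin{equation}\label{eq:central}
b_Y(\eta_Z\otimes\id_Y)=\id_Y\otimes\eta_Z.
\end{equation}
In the Drinfeld center of $\cC$, the only simple objects common to $\cC$ and $\cC^{\mathrm{rev}}$ are $\one$ and $I$. By adjunction, the space of central morphisms $O_\alpha\otimes O_\beta^*\to O_{\alpha'}\otimes O_{\beta'}^*$ is therefore
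\[
\bigoplus_{E\in\{\one,I\}}\Hom_{\cC}(O_\alpha,O_{\alpha'}\otimes E)\otimes\Hom_{\cC}(E\otimes O_\beta^*,O_{\beta'}^*).
\]
By Proposition \ref{prop:C}, the summands $O_\alpha\otimes O_\beta^*$ are simple and pairwise non-isomorphic in the center.

Let $K\subseteq Z$ be the intersection of the kernels of all morphisms $g$ of $\cC$ with $g\eta_Z=0$. Let $q\colon Z\to Z/K$ be the projection. By semisimplicity, $q\eta_Z=0$. The morphism $(\id_Y\otimes q)b_Y$ is adjoint to a morphism $Z\to Y\otimes(Z/K)\otimes Y^*$. The latter kills $\eta_Z$ by \eqref{eq:central}, so it vanishes on $K$. This means that $b_Y(K\otimes Y)\subseteq Y\otimes K$.

Thus $K$ is a subobject of $Z$ in the center, hence a sum of some of the $O_\alpha\otimes O_\beta^*$. Since $q\eta_Z=0$ and no component of $\eta_Z$ vanishes, $K=Z$. This proves injectivity.
\end{proof}

Theorem \ref{thm:main} follows from Proposition \ref{prop:F}, Theorem \ref{thm:zero}, and Theorem \ref{thm:all} applied to $Y\otimes X^*$.

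\section{Two examples}

\subsection{Minimal models}

For $n=1$, write $R\otimes R=\mathbb{C}[x,x']$. Up to grading shifts, $A$ and $B$ are its quotients by $x'-\zeta x$ and by $(x'-x)(x'-\zeta x)$. They give permutation factorizations of $x^d-x'^d$. The category $\cC$ has $d(d-1)$ simple objects, and Theorem \ref{thm:zero} recovers the monoidal equivalence of \cite{DRR,RW}.

\subsection{Calabi--Yau hypersurfaces}

Let $n\geq3$ and $d=n(n+1)/2$. The equation $W=0$ defines a smooth Calabi--Yau stack $\mathcal{X}_n$ in the weighted projective stack $\mathbb{P}(1,2,\ldots,n)$. Let $\cE_0$ be the fusion subcategory of $\cE$ defined by $|\mu|=|\lambda|=0$. It is the product of the root lattice parts of $\cC(\mathfrak{sl}_{n+1},k)$ and $\cC(\mathfrak{sl}_n,k+1)$.

\begin{corollary}
The fusion category $\cE_0$ acts by exact functors on the bounded derived category of coherent sheaves on $\mathcal{X}_n$.
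\end{corollary}

\begin{proof}
The degree of $W$ is the sum of the weights. By Orlov's theorem \cite{Or}, this derived category is then equivalent to the category of $\Z$-graded factorizations of $W$. In our convention, these have their even part in degrees $\Z$ and their odd part in degrees $d/2+\Z$. The bimodules $A^{\otimes n}$, $B^{\otimes(n+1)}$ and $R_\zeta$ lie in integer degrees, hence so do the bimodules attached to the objects of $\cE_0$. Tensoring with $F(X)$, for $X$ in $\cE_0$, therefore preserves this category.
\end{proof}

\begin{thebibliography}{BFGT}

\bibitem[AP]{AP} H. H. Andersen and J. Paradowski, \emph{Fusion categories arising from semisimple Lie algebras}, Comm. Math. Phys. 169 (1995).

\bibitem[BF1]{BF1} N. Behr and S. Fredenhagen, \emph{Matrix factorisations for rational boundary conditions by defect fusion}, J. High Energy Phys. (2015).

\bibitem[BF2]{BF2} N. Behr and S. Fredenhagen, \emph{Fusion of interfaces in Landau--Ginzburg models: a functorial approach}, J. High Energy Phys. (2021).

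\bibitem[BFGT]{BFGT} A. Braverman, M. Finkelberg, V. Ginzburg and R. Travkin, \emph{Mirabolic Satake equivalence and supergroups}, Compos. Math. 157 (2021).

\bibitem[Br]{Br} A. Brugui\`eres, \emph{Cat\'egories pr\'emodulaires, modularisations et invariants des vari\'et\'es de dimension 3}, Math. Ann. 316 (2000).

\bibitem[BR]{BR} I. Brunner and D. Roggenkamp, \emph{B-type defects in Landau--Ginzburg models}, J. High Energy Phys. (2007).

\bibitem[CK]{CK} S. Cautis and J. Kamnitzer, \emph{Quantum K-theoretic geometric Satake: the $SL_n$ case}, Compos. Math. 154 (2018).

\bibitem[CM]{CM} N. Carqueville and D. Murfet, \emph{Adjunctions and defects in Landau--Ginzburg models}, Adv. Math. 289 (2016).

\bibitem[CR]{CR} N. Carqueville and I. Runkel, \emph{On the monoidal structure of matrix bi-factorizations}, J. Phys. A 43 (2010).

\bibitem[DPS]{DPS} J. Du, B. Parshall and L. Scott, \emph{Quantum Weyl reciprocity and tilting modules}, Comm. Math. Phys. 195 (1998).

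\bibitem[DRR]{DRR} A. Davydov, A. Ros Camacho and I. Runkel, \emph{$N=2$ minimal conformal field theories and matrix bifactorisations of $x^d$}, Comm. Math. Phys. 357 (2018).

\bibitem[Dy]{Dy} T. Dyckerhoff, \emph{Compact generators in categories of matrix factorizations}, Duke Math. J. 159 (2011).

\bibitem[El]{El} B. Elias, \emph{Quantum Satake in type A. Part I}, J. Comb. Algebra 1 (2017).

\bibitem[ET]{ET} B. Elias and K. P. Thomas, \emph{Quantum Satake in type A: the general and generic case}, arXiv:2609.23253.

\bibitem[FFRS]{FFRS} J. Fr\"ohlich, J. Fuchs, I. Runkel and C. Schweigert, \emph{Duality and defects in rational conformal field theory}, Nuclear Phys. B 763 (2007).

\bibitem[Ge]{Ge} D. Gepner, \emph{Fusion rings and geometry}, Comm. Math. Phys. 141 (1991).

\bibitem[Ha]{Ha} M. H\"arterich, \emph{Murphy bases of generalized Temperley--Lieb algebras}, Arch. Math. 72 (1999).

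\bibitem[KS]{KS} Y. Kazama and H. Suzuki, \emph{New $N=2$ superconformal field theories and superstring compactification}, Nuclear Phys. B 321 (1989).

\bibitem[La1]{La1} A. Lacabanne, \emph{Drinfeld double of quantum groups, tilting modules and $\mathbb{Z}$-modular data associated to complex reflection groups}, J. Comb. Algebra 4 (2020).

\bibitem[La2]{La2} A. Lacabanne, \emph{Fourier matrices for $G(d,1,n)$ from quantum general linear groups}, J. Algebra 586 (2021).

\bibitem[LVW]{LVW} W. Lerche, C. Vafa and N. Warner, \emph{Chiral rings in $N=2$ superconformal theories}, Nuclear Phys. B 324 (1989).

\bibitem[Mu]{Mu} M. M\"uger, \emph{Galois theory for braided tensor categories and the modular closure}, Adv. Math. 150 (2000).

\bibitem[Or]{Or} D. Orlov, \emph{Derived categories of coherent sheaves and triangulated categories of singularities}, in Algebra, arithmetic, and geometry II, Progr. Math. 270, Birkh\"auser, 2009.

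\bibitem[RW]{RW} A. Ros Camacho and T. Wasserman, \emph{The Landau--Ginzburg/conformal field theory correspondence for $x^d$ and module tensor categories}, preprint, 2022.

\bibitem[Sa]{Sa} S. Sawin, \emph{Quantum groups at roots of unity and modularity}, J. Knot Theory Ramifications 15 (2006).

\end{thebibliography}

\end{document}
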